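\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\pl}{\partial}
\newcommand{\db}{\bar{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\vd}{\overset{\mathtt{v}}{\nabla}}
\newcommand{\hd}{\overset{\mathtt{h}}{\nabla}}

\begin{document}

\title[The X-ray transform for general connections]{The X-ray transform for general connections with hyperbolic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

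\begin{abstract}
We study the attenuated and non-abelian X-ray transforms on compact manifolds with strictly convex boundary and hyperbolic trapped set. The manifold is either nonpositively curved, of any dimension, or a surface without conjugate points. For arbitrary connections and Higgs fields, we prove that the attenuated transform on tensors of any order has only the natural kernel, and that parallel transport between boundary points determines the pair up to gauge. In the presence of trapping this was known for unitary pairs in negative curvature. The proofs rest on a removable singularity theorem at the trapped set, a commutator estimate in nonpositive curvature, and the strong pseudoconvexity of the transport twistor space of an Anosov surface. We also prove that smooth solutions of twisted transport equations have finite degree on all closed Anosov surfaces and all closed nonpositively curved Anosov manifolds.
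\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The non-abelian X-ray transform assigns to a connection and a Higgs field their parallel transport along the geodesics joining boundary points. Its injectivity up to gauge reduces to a linear problem, the injectivity of an attenuated ray transform. Guillarmou, Paternain, Salo and Uhlmann \cite{GPSU} solved both problems on manifolds with strictly convex boundary that may have trapped geodesics. They made two assumptions: the curvature is negative, and the pair is unitary. They asked whether unitarity can be dropped, and whether their result for closed manifolds extends to Anosov metrics.

Unitarity has since been dropped in several \emph{nontrapping} settings \cite{PSUZ,PS1,PS2}. With trapping, a non-unitary parallel transport may grow at an arbitrary exponential rate along long geodesics, and the regularity argument of \cite{GPSU} does not apply. Negative curvature enters at a different step, where it absorbs the attenuation at high vertical frequencies.

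In this paper we remove the first of these obstacles and weaken the curvature assumption in every dimension. On surfaces no sign condition on the curvature remains.

\subsection{Main results in the boundary case}

Let $(M,g)$ be a compact connected oriented Riemannian manifold of dimension $d\geq2$, whose boundary is empty or strictly convex. Write $\varphi_t$ for the geodesic flow on the unit sphere bundle $SM$ and $X$ for its generator. With $\nu$ the inner unit normal, put
\[
\pl_\pm(SM)=\{(x,v)\in\pl(SM)\,;\,\mp\langle v,\nu\rangle>0\}.
\]
Let $\Gamma_-$, respectively $\Gamma_+$, consist of the points whose forward, respectively backward, orbit never leaves $SM$. The \emph{trapped set} is $K=\Gamma_+\cap\Gamma_-$. It is \emph{hyperbolic} if it is empty or if there is a continuous invariant splitting $T(SM)|_K=\R X\oplus E_s\oplus E_u$ such that $D\varphi_t|_{E_s}$ and $D\varphi_{-t}|_{E_u}$ decay exponentially as $t\to+\infty$, uniformly on $K$. If $M$ is closed, then $K=SM$ and this is the Anosov property.

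\begin{Definition}
We call $(M,g)$ \emph{admissible} if $K$ is hyperbolic and one of the following holds:
\begin{itemize}
\item[(a)] the sectional curvature is nonpositive;
\item[(b)] $d=2$ and there are no conjugate points.
\end{itemize}
\end{Definition}

Negatively curved manifolds and simple surfaces are admissible. For another example, take $[-1,1]\times S^1$ with metric $dr^2+a(r)^2d\alpha^2$, where $a$ is positive, even and convex with $a''(0)>0$. The trapped set consists of the two orbits over $r=0$, and the surface is flat wherever $a$ is affine. Small perturbations remain admissible, by Theorem \ref{thm:CEG} below and the openness of the Anosov property. They may have regions of positive curvature.

\medskip
\noindent{\bf Attenuated ray transform.}
Let $\mc E\to M$ be a complex vector bundle, $\nabla$ any connection on it, and $\Phi\in C^\infty(M;\mathrm{End}(\mc E))$ any Higgs field. We pull these back to $SM$ and write $\mathbb X=\nabla_X$. A section over $SM$ has an expansion $f=\sum_{\ell\geq0}f_\ell$ in vertical spherical harmonics. As in \cite{GPSU}, $f$ has \emph{degree $m$} if $f_\ell=0$ for $\ell>m$, so degree $-1$ means $f=0$.

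For $f\in C^\infty(SM;\mc E)$ and $y\in\pl_-(SM)\setminus\Gamma_-$, solve $(\mathbb X+\Phi)u=-f$ along the orbit of $y$ with $u=0$ at the exit point. The attenuated ray transform is $I_{\nabla,\Phi}f(y)=u(y)$.

\begin{Theorem}\label{thm:linear}
Let $(M,g)$ be admissible with nonempty boundary, and let $\mc E,\nabla,\Phi$ be arbitrary. If $f\in C^\infty(SM;\mc E)$ has degree $m\geq0$ and $I_{\nabla,\Phi}f=0$, then
\[
f=-(\mathbb X+\Phi)u,\qquad u|_{\pl(SM)}=0,
\]
for some $u\in C^\infty(SM;\mc E)$ of degree $m-1$.
\end{Theorem}

\noindent{\bf Parallel transport between boundary points.}
For each geodesic $\gamma$ from $\pl M$ to $\pl M$, the equation $\nabla_{\dot\gamma}e+\Phi e=0$ defines an isomorphism between the fibres at the endpoints. We denote this family of isomorphisms by $T^{\nabla,\Phi}$.

\begin{Theorem}\label{thm:nonlinear}
Let $(M,g)$ be admissible with nonempty boundary, and let $(\nabla,\Phi)$ and $(\tilde\nabla,\tilde\Phi)$ be arbitrary pairs on $\mc E$. If $T^{\nabla,\Phi}=T^{\tilde\nabla,\tilde\Phi}$, there is a smooth automorphism $Q$ of $\mc E$ with
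\[
Q|_{\pl M}=\id,\qquad \tilde\nabla=Q^{-1}\nabla Q,\qquad \tilde\Phi=Q^{-1}\Phi Q.
\]
If both connections preserve a Hermitian metric, then $Q$ is unitary.
\end{Theorem}

These theorems contain Theorems 1.1 and 1.2 of \cite{GPSU}. The other closest results concern:
\begin{itemize}
\item general pairs on nontrapping negatively curved manifolds \cite{PS1}, where nonconvex boundaries are also allowed for data supported in the interior;
\item general pairs when $d\geq3$ and $M$ has a strictly convex function \cite{PSUZ}, which excludes trapping but allows conjugate points;
\item simple surfaces, for unitary pairs \cite{PSU12} and general pairs \cite{PS2}, and recently unitary pairs on simple asymptotically hyperbolic surfaces \cite{EG};
\item the transform without attenuation on admissible manifolds \cite{G1,Le}.
\end{itemize}
To our knowledge, when $K\neq\emptyset$ the two theorems are new for general pairs even in constant negative curvature. They are also new for unitary pairs of higher rank once the curvature is not negative.

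The next result replaces the resolvent analysis of \cite{GPSU}. It assumes no bound on the solution near $K$ and no relation between the attenuation and the hyperbolicity rates.

\begin{Theorem}\label{thm:removable}
Let $(M,g)$ have nonempty strictly convex boundary and hyperbolic trapped set $K$. Let $\mc A\in C^\infty(SM;\C^{n\times n})$ and $f\in C^\infty(SM;\C^n)$. Every solution $u\in C^\infty(SM\setminus K;\C^n)$ of $(X+\mc A)u=-f$ extends smoothly to $SM$.
\end{Theorem}

\subsection{Main results in the closed case}

Let $\Omega_\ell$ be the space of smooth sections $u$ with $u=u_\ell$. Then $\mathbb X=\mathbb X_++\mathbb X_-$ with $\mathbb X_\pm:\Omega_\ell\to\Omega_{\ell\pm1}$. Elements of $\ker\mathbb X_+\cap\Omega_\ell$, $\ell\geq1$, are the \emph{twisted conformal Killing tensors} (CKTs). A closed manifold is admissible precisely when it is Anosov and either nonpositively curved or two-dimensional, since Anosov metrics have no conjugate points \cite{Kl}.

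\begin{Theorem}\label{thm:closed}
Let $(M,g)$ be closed and admissible, and let $\mc E,\nabla,\Phi$ be arbitrary. If $u\in C^\infty(SM;\mc E)$ and $(\mathbb X+\Phi)u$ has degree $m$, then $u$ has finite degree. If there are no nontrivial twisted CKTs, then $u$ has degree $\max\{m-1,0\}$.
\end{Theorem}

For $d=2$ this answers the question on Anosov manifolds in \cite{GPSU}. The theorem was known in negative curvature \cite{GPSU,PS1}, and on Anosov surfaces without attenuation \cite{PSU14,G2}. In nonpositive curvature, \cite{PS1} treats Higgs fields under the additional hypothesis that the Fourier coefficients decay exponentially. The Anosov assumption cannot simply be omitted: on a flat torus every function of $v$ solves $Xu=0$.

\medskip
\noindent{\bf Methods.}
In case (a) we use the frequency weights of Paternain and Salo \cite{PS1}, together with a second weight of order zero that is convex along the flat planes. In case (b) we use the transport twistor space of Bohr and Paternain \cite{BP}, which was studied for closed surfaces in \cite{BLP}. The new point is that the Anosov property makes this complex surface strongly pseudoconvex. The $L^2$ theory of $\db$ then takes the place of holomorphic integrating factors. Theorem \ref{thm:removable} is proved by estimating derivatives along unstable discs, an idea familiar from Liv\v{s}ic regularity theory \cite{LMM}. Here the estimate is closed by using that every such disc has many points away from $K$.

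\medskip
\noindent{\bf Open questions.}
We do not treat manifolds of dimension $d\geq3$ with some positive curvature. In particular, we do not settle the questions of \cite{GPSU} on general simple or Anosov manifolds in these dimensions.

\medskip
\noindent{\bf Structure of the paper.}
Section \ref{sec:prelim} fixes notation. Sections \ref{sec:npc} and \ref{sec:surf} prove finite degree in cases (a) and (b). Section \ref{sec:ckt} determines the degree and proves Theorem \ref{thm:closed}. Theorems \ref{thm:removable} and \ref{thm:linear} are proved in Section \ref{sec:reg}, and Theorem \ref{thm:nonlinear} in Section \ref{sec:gauge}.

\section{Attenuated ray transform and connections}\label{sec:prelim}

Choose a bundle $\mc E'$ with $\mc E\oplus\mc E'\cong M\times\C^n$, and give it any connection and the zero Higgs field. The direct sum operator preserves $\mc E$, and the inclusion of $\mc E$ preserves degrees. It therefore suffices to study
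\begin{equation}\label{eq:transport}
(X+A+\Phi)u=-f,\qquad u\in C^\infty(SM;\C^n).
\end{equation}
Here $A$ is an arbitrary matrix of $1$-forms, viewed as a function on $SM$, and $\Phi$ is an arbitrary matrix function on $M$. Both $X=X_++X_-$ and $A=A_++A_-$ split into parts mapping $\Omega_\ell$ to $\Omega_{\ell\pm1}$. Norms and inner products are those of $L^2(SM;\C^n)$ unless stated otherwise, and $X_+^*=-X_-$ on functions vanishing at the boundary.

Let $\hd$ and $\vd$ be the horizontal and vertical gradients with values in $v^\perp$, and let $R(x,v)w=R_x(w,v)v$. We will use the Pestov identity in the following form \cite[Proposition 3.5]{GPSU}: if $z\in\Omega_\ell$ vanishes on $\pl(SM)$, then
\begin{equation}\label{eq:pestov}
(2\ell+d-1)\norm{X_+z}^2=(2\ell+d-3)\norm{X_-z}^2+\norm{\hd z}^2-(R\vd z,\vd z).
\end{equation}

\section{Finite degree in nonpositive curvature}\label{sec:npc}

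\begin{Theorem}\label{thm:npc}
Let $(M,g)$ have nonpositive curvature and hyperbolic trapped set. If $u$ solves \eqref{eq:transport}, $u|_{\pl(SM)}=0$ and $f$ has finite degree, then $u$ has finite degree.
\end{Theorem}

The boundary may be empty. We will study $\sum(1+\ell)^\tau u_\ell$ as $\tau\to\infty$. In this section, constants never depend on $\tau\geq1$, and $o(1)$ refers to $\tau\to\infty$.

\subsection{Vertical operators}
A \emph{vertical operator of order $k$} is a family of operators in $\Psi^k_{1,0}(S_xM)$ depending smoothly on $x$. If it depends on $\tau$, we require all its seminorms to be bounded in $\tau$. By its symbol we mean its principal symbol, a function of $(x,v,\xi)$ with $\xi\in v^\perp$. Functions on the compact manifold
\[
\mc F=\{(x,v,\xi)\,;\,v,\xi\in S_xM,\ v\perp\xi\}
\]
are regarded as symbols homogeneous of degree zero. Let $X_1$ and $X_2$ be the vector fields on $\mc F$ that move $x$ in the direction $v$ and $\xi$ respectively, and parallel transport $(v,\xi)$.

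The operator $\Lambda$ equal to $1+\ell$ on $\Omega_\ell$ is vertical of order one, with symbol $|\xi|$. If $\theta$ ranges over a bounded set of symbols of order zero on $\R$, then $\theta(\Lambda)$ is vertical of order zero with symbol $\theta(|\xi|)$ \cite[Chapter XII, \S1]{Ta}. We apply this to the multipliers
\[
\theta_\ell=\Big(\frac{\ell}{\ell+2}\Big)^\tau,\qquad \theta'_\ell=\Big(\frac{\ell}{\ell+1}\Big)^\tau,
\]
denoted by $\theta$ and $\theta'$. For $\ell\geq1$ each has the form $e^{-\tau h(\ell)}$ with $h(\ell)\asymp1/\ell$ and $|\ell^kh^{(k)}|\leq C_kh$. This gives the uniform symbol bounds. Set
\[
\eps_\ell=\frac{1-\theta_\ell}{1+\ell},\qquad n_\ell=(1+\ell)(1-\theta_\ell).
\]
Using $te^{-t}\leq1-e^{-t}\asymp\min(1,t)$, we also obtain
\begin{equation}\label{eq:theta}
n_\ell\asymp\min(1+\ell,\tau),\qquad \eps_{\ell+1}\asymp\eps_\ell,\qquad |\theta_{\ell+1}-\theta_\ell|\leq C\eps_\ell.
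\end{equation}

Let $\nabla_1,\dots,\nabla_d$ be the horizontal lifts to $SM$ of a local orthonormal frame of $M$. They commute with $\Lambda$, and $X=\sum v^j\nabla_j$. We write $\nabla_xz=(\nabla_jz)_j$, so that $|\nabla_xz|^2=|Xz|^2+|\hd z|^2$. The raising and lowering parts of multiplication by $v^j$ are $v^j_\pm=\frac12(v^j\pm[\Lambda,v^j])$, with symbols $\frac12(v^j\mp i\xi^j/|\xi|)$. Define
\[
P=X_++\theta X_-=\sum_jp_j\nabla_j,\qquad p_j=v^j_++\theta v^j_-.
\]
Its formal adjoint is $P^*=-X_--X_+\theta$.

If $B$ is a scalar vertical operator of order zero with symbol $b$, then $[p_j,B]$ has order $-1$. The operator $[\nabla_j,B]$ has order zero, and its symbol is the horizontal derivative of $b$. Thus
\begin{equation}\label{eq:comm}
\norm{([P,B]-B^\sharp)z}\leq C\norm{\Lambda^{-1}\nabla_xz},\qquad B^\sharp:=\sum_jp_j[\nabla_j,B].
\end{equation}
The operator $B^\sharp$ does not depend on the frame. It is vertical of order zero with symbol $Yb$, where
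\[
Y=\tfrac12(1+\theta)X_1-\tfrac i2(1-\theta)X_2.
\]
In symbols, $\theta\in[0,1]$ is a function of $|\xi|$, so it is constant along $X_1$ and $X_2$.

Finally, put $\mc K=\Lambda^{-1}(\vd)^*(-R)\vd\Lambda^{-1}\geq0$. Its symbol $k\geq0$ is minus the sectional curvature of the plane spanned by $v,\xi$. The expression $\langle R\vd z,\vd z\rangle$ is a quadratic form, with coefficients depending only on $x$, in the derivatives of $z$ along the rotation fields of $S_xM$. These fields commute with $\Lambda$, and hence so does $\mc K$.

\subsection{A commutator estimate}

\begin{Lemma}\label{lem:basic}
There are $c,C>0$ such that, for all smooth $z$ vanishing on $\pl(SM)$,
\begin{multline}\label{eq:basic}
\norm{P^*z}^2+c\sum_\ell n_\ell\big(\norm{\Lambda^{-1}\nabla_xz_\ell}^2+(\mc Kz_\ell,z_\ell)\big)\\
\leq\norm{Pz}^2+C\sum_\ell n_\ell^{-1}\big(\norm{(Pz)_\ell}^2+\norm{(P^*z)_\ell}^2\big).
\end{multline}
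\end{Lemma}

\begin{proof}
Put $a_\ell=X_+z_{\ell-1}$ and $b_\ell=X_-z_{\ell+1}$, with $a_0=0$ and $\theta_{-1}=0$. Then
\[
(Pz)_\ell=a_\ell+\theta_\ell b_\ell,\qquad -(P^*z)_\ell=b_\ell+\theta_{\ell-1}a_\ell.
\]
Solving for $a_\ell,b_\ell$, and using $1-\theta_\ell\theta_{\ell-1}\geq1-\theta_\ell$ and $\eps_\ell=(1-\theta_\ell)^2/n_\ell$, we get
\begin{equation}\label{eq:err}
\mc R:=\sum_\ell\eps_\ell\big(\norm{a_\ell}^2+\norm{b_\ell}^2\big)\leq4\sum_\ell n_\ell^{-1}\big(\norm{(Pz)_\ell}^2+\norm{(P^*z)_\ell}^2\big).
\end{equation}
On the other hand,
\begin{align*}
\norm{Pz}^2-\norm{P^*z}^2
&=\sum_\ell\Big[(1-\theta_{\ell-1}^2)\norm{a_\ell}^2-(1-\theta_\ell^2)\norm{b_\ell}^2+2(\theta_\ell-\theta_{\ell-1})\re(a_\ell,b_\ell)\Big]\\
&\geq\sum_\ell(1-\theta_\ell^2)\big(\norm{X_+z_\ell}^2-\norm{X_-z_\ell}^2\big)-C\mc R\\
&\geq c\sum_\ell\eps_\ell\big(\norm{\hd z_\ell}^2-(R\vd z_\ell,\vd z_\ell)\big)-C\mc R.
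\end{align*}
The first inequality uses \eqref{eq:theta}, and the second uses \eqref{eq:pestov} and $R\leq0$. Since $\sum\eps_\ell\norm{Xz_\ell}^2\leq C\mc R$, we may replace $\hd$ by $\nabla_x$. Now use $\eps_\ell=n_\ell(1+\ell)^{-2}$ and \eqref{eq:err}.
\end{proof}

Call a family $z=z(\tau)$ of smooth functions vanishing on $\pl(SM)$ \emph{tame} if $\norm z+\norm{Pz}$ is bounded and $\norm{z_\ell}+\norm{\nabla_xz_\ell}=o(1)$ for every fixed $\ell$.

\begin{Lemma}\label{lem:tame}
Every tame family satisfies $\norm{Pz}^2-\norm{P^*z}^2\geq-o(1)$ and
\[
\norm{\Lambda^{-1/2}z}+\norm{\Lambda^{-1}\nabla_xz}+(\mc Kz,z)=o(1).
\]
\end{Lemma}

\begin{proof}
Fix $L$ and take $\tau\geq L$. The terms with $\ell\leq L$ in the last sum of \eqref{eq:basic} are $o(1)$. By \eqref{eq:theta}, the remaining terms add up to at most $CL^{-1}(\norm{Pz}^2+\norm{P^*z}^2)$. Taking $L$ large shows first that $\norm{P^*z}$ is bounded as $\tau\to\infty$. As $L$ is arbitrary, the last sum is then $o(1)$, which gives the first claim.

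It also follows that the sum on the left of \eqref{eq:basic} is bounded. Hence the modes $\ell>L$ contribute $O(L^{-1})$ to $\norm{\Lambda^{-1}\nabla_xz}^2+(\mc Kz,z)$, while the modes $\ell\leq L$ contribute $o(1)$. The same splitting applies to $\norm{\Lambda^{-1/2}z}^2$.
\end{proof}

\subsection{A weight along the flat planes}
Hyperbolicity is used only in the next lemma.

\begin{Lemma}\label{lem:weight}
There are a real $\psi\in C^\infty(\mc F)$ and $C_0>0$ such that
\[
\tfrac14(1+t)^2X_1^2\psi+\tfrac14(1-t)^2X_2^2\psi+C_0k\geq1\quad\text{on $\mc F$, for all }t\in[0,1].
\]
\end{Lemma}

\begin{proof}
Let $\mc F_0=\{k=0\}$. Since $R$ is semidefinite, $R(x,v)\xi=0$ on $\mc F_0$. A complete orbit of $X_1$ in $\mc F_0$ would therefore give a parallel unit Jacobi field perpendicular to a trapped geodesic, which hyperbolicity forbids. By compactness, there is $T$ such that $\mc F_0$ contains no orbit segment of length $T$.

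Embed $M$ in a closed Riemannian manifold, so that $X_1$ has a complete flow $\phi_t$ on the enlarged $\mc F$. Choose a smooth $\chi\geq0$ there whose zero set is exactly $\mc F_0$, and put $\psi_0=\int_0^T(T-t)\chi\circ\phi_t\,dt$. On $\mc F_0$ we have
\[
X_1\psi_0=\int_0^T\chi\circ\phi_t\,dt\geq c>0.
\]
For $\psi=e^{\lambda\psi_0}$ this gives $X_1^2\psi\geq(c^2\lambda^2-C\lambda)\psi$ and $X_2^2\psi\geq-C\lambda\psi$ on $\mc F_0$. Take $\lambda$ large and multiply $\psi$ by a large constant. The first two terms in the statement then add up to at least $2$ on $\mc F_0\times[0,1]$. Compactness provides $C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:npc}]
Suppose that $u$ has infinite degree. Then $L^\tau/\norm{\Lambda^\tau u}\to0$ for every $L$. Put $w=\Lambda^\tau u/\norm{\Lambda^\tau u}$. Each fixed mode of $w$ tends to zero in $C^\infty$. Multiplying the $\ell$th mode of \eqref{eq:transport} by $\ell^\tau/\norm{\Lambda^\tau u}$ gives
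\[
Pw+\mc A_\tau w=o(1)\ \text{ in }L^2,\qquad \mc A_\tau=A_++\theta'\Phi+\theta A_-.
\]
Here $\mc A_\tau$ is vertical of order zero, and its $L^2$ operator norm is bounded by a constant $a$ depending only on $A$ and $\Phi$. In particular $w$ is tame.

Fix $\sigma>a^2$. Let $\Psi$ and $B$ be scalar vertical operators, independent of $\tau$, with symbols $\psi$ and $e^{\sigma\psi}$. Put $Q=\Psi^\sharp$ and $z=Bw$. The operators $B^\sharp-\sigma QB$ and $[B,\mc A_\tau]$ have order $-1$. By \eqref{eq:comm} and Lemma \ref{lem:tame} for $w$,
\begin{equation}\label{eq:upper}
(P-\sigma Q)z=-\mc A_\tau z+o(1)\quad\text{in }L^2.
\end{equation}
Moreover,
\[
\norm{\Lambda^{-1}z}+\norm{\Lambda^{-1}\nabla_xz}\leq C\big(\norm{\Lambda^{-1}w}+\norm{\Lambda^{-1}\nabla_xw}\big)=o(1),
\]
so $z$ is also tame. Since $B$ is elliptic, $1=\norm w\leq C\norm z+o(1)$.

Subtracting $\norm{(P-\sigma Q)^*z}^2$ and integrating by parts, we find
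\begin{equation}\label{eq:expand}
\norm{(P-\sigma Q)z}^2\geq\big(\norm{Pz}^2-\norm{P^*z}^2\big)+\sigma^2([Q^*,Q]z,z)+2\sigma\re([P,Q^*]z,z).
\end{equation}
By Lemma \ref{lem:tame}, the first term is at least $-o(1)$. The second is $o(1)$, because $[Q^*,Q]$ has order $-1$. In the third, \eqref{eq:comm} allows us to replace $[P,Q^*]$ by $(Q^*)^\sharp$ with an error $o(1)$. The symbol of $(Q^*)^\sharp$ is $Y\overline Y\psi$, and
\[
\re Y\overline Y\psi=\tfrac14(1+\theta)^2X_1^2\psi+\tfrac14(1-\theta)^2X_2^2\psi\geq1-C_0k.
\]
The sharp G\aa rding inequality on the fibres now gives
\[
\re((Q^*)^\sharp z,z)\geq\norm z^2-C_0(\mc Kz,z)-C\norm{\Lambda^{-1/2}z}^2=\norm z^2-o(1).
\]
Together, \eqref{eq:upper} and \eqref{eq:expand} yield $2\sigma\norm z^2\leq a^2\norm z^2+o(1)$. This is impossible, since $\sigma>a^2$ and $\norm z$ stays away from zero.
\end{proof}

\section{Finite degree on Anosov surfaces}\label{sec:surf}

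\begin{Theorem}\label{thm:surf}
Let $(M,g)$ be a closed Anosov surface, not necessarily orientable. If $u$ solves \eqref{eq:transport} and $f$ has finite degree, then $u$ has finite degree.
\end{Theorem}

After passing to a double cover we may assume that $M$ is oriented. Let $\kappa$ be the Gaussian curvature, let $V$ generate the rotation of the fibres, and put $H=[V,X]$. Then $[V,H]=-X$ and $[X,H]=\kappa V$. For $k\in\mathbb Z$ let $\mc H_k$ be the space of smooth functions with $Vw=ikw$. The operators $\eta_\pm=\frac12(X\mp iH)$ map $\mc H_k$ to $\mc H_{k\pm1}$. In this section, subscripts on Fourier modes refer to the spaces $\mc H_k$.

\begin{Lemma}\label{lem:riccati}
There is a real $\psi\in C^\infty(SM)$ with $X^2\psi-(X\psi)^2-\kappa>0$. In particular, $\chi(M)<0$.
\end{Lemma}

\begin{proof}
The stable and unstable lines are never vertical \cite{Kl}. Their slopes $r_\pm$ are therefore continuous, nowhere equal, and solve $Xr+r^2+\kappa=0$. For $y_0=|r_+-r_-|^{-1/2}$ we compute
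\[
Xy_0=\tfrac12(r_++r_-)y_0,\qquad X^2y_0+\kappa y_0=-\tfrac14y_0^{-3}<0.
\]
Let $y=\int\beta(t)\,y_0\circ\varphi_t\,dt$, where $\beta\in C_c^\infty(\R)$ is a sufficiently concentrated approximate identity. Then $y>0$ and $X^2y+\kappa y<0$. Since $X^2y=\int\beta''(t)\,y_0\circ\varphi_t\,dt$, both inequalities persist when $y_0$ is replaced by a smooth function uniformly close to it. Now $y$ is smooth, and we take $\psi=-\log y$. Integrating the resulting inequality over $SM$ gives $\int_M\kappa<0$.
\end{proof}

\subsection{The transport twistor space}
We recall the construction of \cite{BP}. Let $Z\subset TM$ be the open unit disc bundle, $\Sigma\subset Z$ the zero section, and $\mathbb D\subset\C$ the open unit disc. The map $SM\times\mathbb D\to Z$, $(x,v,\mu)\mapsto\mu v$, is a circle bundle whose fibres are generated by $\mathbf V=V-i\mu\pl_\mu+i\bar\mu\pl_{\bar\mu}$. The vector field $\Xi=\mu^2\eta_++\eta_-$ satisfies
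\[
[\Xi,\pl_{\bar\mu}]=0,\qquad[\mathbf V,\Xi]=-i\Xi,\qquad[\mathbf V,\pl_{\bar\mu}]=-i\pl_{\bar\mu}.
\]
Thus the span of $\Xi$ and $\pl_{\bar\mu}$ descends to an involutive bundle $T^{0,1}Z$. It meets its conjugate trivially because $|\mu|<1$. This makes $Z$ a complex surface, in which $\Sigma$ and the fibres of $Z\to M$ are complex curves. Declaring $\Xi,\pl_{\bar\mu}$ orthonormal defines a smooth Hermitian metric on $Z$.

Identify $Z\setminus\Sigma$ with $SM\times(0,\infty)$ by setting $\mu=e^{-s}$. There $T^{0,1}Z$ is spanned by
\[
L_1=e^s\Xi=\cosh s\,X+i\sinh s\,H,\qquad L_2=-2e^{-s}\pl_{\bar\mu}=\pl_s-iV.
\]
With $q=\cosh s\sinh s$, the structure equations give $[L_1,L_2]=[\bar L_2,L_2]=0$ and
\begin{equation}\label{eq:brackets}
[\bar L_1,L_1]=-q\kappa(L_2-\bar L_2),\qquad[\bar L_1,L_2]=q^{-1}(L_1-\cosh2s\,\bar L_1).
\end{equation}
The Levi form of a real function $\phi$ has entries $\phi_{jk}=\bar L_jL_k\phi-[\bar L_j,L_k]^{0,1}\phi$. Hence
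\begin{equation}\label{eq:levi}
\phi_{11}=\bar L_1L_1\phi+q\kappa L_2\phi,\qquad\phi_{12}=\bar L_1L_2\phi-q^{-1}L_1\phi,\qquad\phi_{22}=\bar L_2L_2\phi.
\end{equation}
Near $s=0$ we use the frame $e_1=L_1$, $e_2=sL_2$. We abbreviate plurisubharmonic to psh.

\begin{Proposition}\label{prop:convex}
The surface $Z$ has a smooth psh exhaustion that is strictly psh outside a compact set. Its only compact irreducible curve is $\Sigma$.
\end{Proposition}

\begin{proof}
Take $\psi$ from Lemma \ref{lem:riccati} and put $\phi^\infty=-\log s+\psi$. By \eqref{eq:levi}, its Levi matrix in the frame $e_1,e_2$ is
\begin{equation}\label{eq:leviinf}
\begin{pmatrix}X^2\psi-\kappa&-X\psi\\-X\psi&1\end{pmatrix}+O(s).
\end{equation}
This is uniformly positive definite for small $s$. Fix $c_0$ such that $\phi^\infty$ is strictly psh on $\{\phi^\infty\geq c_0\}$. Choose a smooth convex function $\lambda$ that vanishes on $(-\infty,c_0]$, has positive derivative on $(c_0,\infty)$, and has derivative $1$ near $+\infty$. Then $\rho_1=\lambda(\phi^\infty)$, extended by zero to $\Sigma$, is the required exhaustion.

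Let $\alpha$ be the pullback to $Z$ of the area form of $M$. For $W=a\Xi+b\pl_{\bar\mu}$ we have
\[
-i\alpha(\overline W,W)=\tfrac12|a|^2(1-|\mu|^4).
\]
So $\alpha$ is positive on every complex line that is not tangent to a fibre. A compact irreducible curve $C$ cannot lie in a fibre, which is a disc. Thus $\int_C\alpha>0$, and $C$ is homologous to $j\Sigma$ with $j>0$. The oriented normal bundle of $\Sigma$ is $TM$, so $C\cdot\Sigma=j\chi(M)<0$. Distinct irreducible curves have nonnegative intersection number, and therefore $C=\Sigma$.
\end{proof}

We use the following theorem of Grauert \cite{Gr1,Gr2}. Suppose that a complex manifold has a smooth exhaustion that is strictly psh outside a compact set. Then it admits a proper holomorphic map onto a Stein space, which is biholomorphic outside the union of its compact irreducible analytic subsets of positive dimension. In our case it follows that global holomorphic functions provide local coordinates at every point of $Z\setminus\Sigma$.

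\begin{Lemma}\label{lem:kahler}
There is $\phi\in C^\infty(Z\setminus\Sigma)$ with the following properties:
\begin{enumerate}
\item $\phi-\log|\mu|^2$ extends smoothly across $\Sigma$;
\item $\phi=a_1\phi^\infty+\mathrm{const}$ for small $s$, where $a_1\geq3$;
\item $\omega=i\pl\db\phi$ extends to a K\"ahler form on $Z$.
\end{enumerate}
Moreover, $e^{-\phi}$ defines a smooth Hermitian metric with curvature $\omega$ on the line bundle $\mc L=\mc O(-\Sigma)$.
\end{Lemma}

\begin{proof}
Since $\int_M\kappa<0$, there is $b\in C^\infty(M)$ for which $(X^2+H^2)b-2\kappa=\Delta_gb-2\kappa$ is a positive constant. Put
\[
\phi^0=\log|\mu|^2+|\mu|^2+b=-2s+e^{-2s}+b.
\]
By \eqref{eq:levi}, as $s\to\infty$ we have, uniformly on $SM$,
\[
e^{-2s}\phi^0_{11}\to\tfrac14(\Delta_gb-2\kappa),\qquad\phi^0_{12}\to0,\qquad e^{2s}\phi^0_{22}=4.
\]
So the Levi form of $\phi^0$ is uniformly positive in the frame $\Xi,\pl_{\bar\mu}$ on a punctured neighbourhood of $\Sigma$.

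Let $Z_0$ be the compact set $\Sigma\cup\{\phi^\infty\leq c_0+1\}$. Take a cutoff $\chi_0$ supported in the interior of $Z_0$ and equal to $1$ near $\Sigma$. By Grauert's theorem there is a finite sum $\rho_2=\sum|F_j|^2$, with $F_j$ holomorphic on $Z$, that is strictly psh on $Z_0$ outside a neighbourhood of $\Sigma$ as small as we please. For a suitable choice of $\rho_2$ and large $a_2$, the function $\chi_0\phi^0+a_2\rho_2$ thus has uniformly positive Levi form on $Z_0\setminus\Sigma$. Take $\chi_1\in C_c^\infty(Z)$ equal to $1$ near $Z_0$, and set
\[
\phi=\chi_0\phi^0+a_2\chi_1\rho_2+a_1\rho_1.
\]
The function $\rho_1$ is psh everywhere and strictly psh on $\{\phi^\infty\geq c_0+1\}$. Hence $\phi$ is strictly psh for large $a_1$, and (1) and (2) hold.

A local holomorphic defining function $\zeta$ of $\Sigma$ is holomorphic in $\mu$. It is therefore $\mu$ times a smooth nonvanishing function. So $|\zeta|^2e^{-\phi}$ is smooth and positive, and defines a metric on $\mc L$. Its curvature is a smooth extension of $i\pl\db\phi$, positive along $\Sigma$ by the uniform lower bound.
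\end{proof}

\subsection{Solving the adjoint equation}
Let $B=-(A+\Phi)^*=B_{-1}+B_0+B_1$, where the entries of $B_k$ lie in $\mc H_k$. The formal adjoint of $X+A+\Phi$ is $-(X+B)$.

\begin{Proposition}\label{prop:solve}
There is an integer $\tau_0\geq1$ with the following property. For all integers $\tau\geq\tau_0$ and $p\geq\tau-1$, and every $\C^n$-valued $h\in\mc H_p$, the equation $(X+B)w=h$ has a distributional solution of the form $w=\sum_{k\geq\tau}w_k$.
\end{Proposition}

\begin{proof}
For $b\in\mc H_k$ with $k\geq-1$, define a $(0,1)$-form $[b]$ by
\[
[b](\Xi)=\mu^{k+1}b,\qquad[b](\pl_{\bar\mu})=0.
\]
It descends smoothly to $Z$, because $\mathbf V(\mu^{k+1}b)=-i\mu^{k+1}b$. These forms are $\db$-closed, and the wedge product of any two of them is zero. Thus
\[
\db_E=\db+[B_{-1}]+[B_0]+[B_1]
\]
has square zero. By \cite{KM} it defines a holomorphic structure $E$ on $Z\times\C^n$, as in \cite{BP}. Also $\db_E[h]=0$. Off $\Sigma$ we have $[b](L_1)=e^{-ks}b$ and $[b](L_2)=0$.

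Give $E$ the standard Hermitian metric. Give $\det T^{1,0}Z$ a metric for which $\bar e_1\wedge\bar e_2$ has unit length for small $s$. We claim that both Chern curvatures are bounded with respect to $\omega$.

Only the region $s\leq s_0$, with $s_0$ small, needs attention. There $\omega$ is uniformly equivalent, by \eqref{eq:leviinf}, to the metric making $e_1,e_2$ orthonormal. The fields $e_j,\bar e_j$ extend smoothly to $SM\times[0,s_0]$. By \eqref{eq:brackets} and $[\bar e_2,e_2]=e_2-\bar e_2$, their brackets are combinations of these fields with coefficients in $C^\infty(SM\times[0,s_0])$. Consequently, in the given unitary frame, the $\db$-operator of each bundle has the form $\db+\beta$ with $\beta(e_j)$ smooth up to $s=0$. The Chern connection form is $\beta-\beta^*$, so its curvature has bounded coefficients in the frame $e_j,\bar e_j$. This proves the claim.

For all large $\tau$, the curvature of $G=E\otimes\det T^{1,0}Z\otimes\mc L^\tau$ is therefore at least $\omega\otimes\id$ in the sense of Nakano. We apply the H\"ormander--Demailly theorem \cite[Th\'eor\`eme 4.1]{De}. On a K\"ahler surface with a smooth psh exhaustion, and under this curvature condition, it states that each $\db$-closed $G$-valued $(2,1)$-form in $L^2$ is $\db$ of a $G$-valued $(2,0)$-form in $L^2$. Such forms are the same as $(0,1)$-forms and sections with values in $E\otimes\mc L^\tau$, with equivalent norms.

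Since $p+1\geq\tau$, the form $[h]$ is smooth with values in $E\otimes\mc L^\tau$. For small $s$ its coefficients in the frame $e_1,e_2$ are bounded, and
\[
e^{-\tau\phi}\,dV_\omega\asymp s^{a_1\tau-3}\,ds\,dV_{SM}.
\]
So $[h]$ is square integrable, and we obtain $F$ with
\[
\db_EF=[h],\qquad\int_Z|F|^2e^{-\tau\phi}\,dV_\omega<\infty.
\]
By ellipticity $F$ is a smooth section of $E\otimes\mc L^\tau$. Thus it is a smooth $\C^n$-valued function vanishing to order $\tau$ on $\Sigma$. Since $\pl_{\bar\mu}F=0$, we can write $F=\sum_{k\geq\tau}\mu^kw_k$ with $w_k\in\mc H_k$. The $L^2$ bound gives
\[
\sum_k\norm{w_k}^2\int_0^{s_0}e^{-2ks}s^{a_1\tau-3}\,ds<\infty.
\]
Hence $\norm{w_k}$ grows at most polynomially, and $w=\sum w_k$ is a distribution. Evaluating $\db_EF=[h]$ on $L_1$ gives
\[
\big(e^{-s}(\eta_++B_1)+B_0+e^s(\eta_-+B_{-1})\big)\sum_ke^{-ks}w_k=e^{-ps}h.
\]
Comparing Fourier modes shows that $(X+B)w=h$.
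\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surf}]
Take $\tau\geq\tau_0$ larger than the degree of $f$. For $p\geq\tau-1$, apply Proposition \ref{prop:solve} with $h=u_p$. Then
\[
\norm{u_p}^2=(u,(X+B)w)=-((X+A+\Phi)u,w)=(f,w)=0.
\]
The complex conjugate $\bar u$ solves an equation of the same type, so the sufficiently negative modes of $u$ vanish too.
\end{proof}

\section{Twisted CKTs and ray transforms}\label{sec:ckt}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Theorems \ref{thm:npc} and \ref{thm:surf} show that $u$ has finite degree. Suppose that its top nonzero mode is $u_\ell$ with $\ell\geq\max\{m,1\}$. The mode $\ell+1$ of the equation reads $\mathbb X_+u_\ell=0$, so $u_\ell$ is a nontrivial twisted CKT.
\end{proof}

For the boundary case we need two lemmas of a standard kind; compare \cite{DS} and \cite[Section 5]{GPSU}. We include proofs, since our connections are not unitary. A function is \emph{flat} if it vanishes to infinite order on $\pl(SM)$.

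\begin{Lemma}\label{lem:jets}
Let $u$ solve \eqref{eq:transport} with $u|_{\pl(SM)}=0$, where $f$ has degree $m$. There is a smooth $p$ of degree $m-1$ such that $u-p$ is flat.
\end{Lemma}

\begin{proof}
Let $\varrho$ be a boundary defining function on $M$ with gradient $\nu$ along $\pl M$. Suppose that $u=\varrho^kw$ with $k\geq1$ and $w$ smooth. Then $\varrho^{1-k}f$ is smooth, has degree $m$, and equals $-k\langle v,\nu\rangle w$ on $\pl(SM)$.

A polynomial of degree at most $m$ that vanishes on the equator $\{v_d=0\}$ of the unit sphere agrees on the sphere with $v_d$ times a polynomial of degree at most $m-1$. To see this, reduce it to the form $a(v')+v_db(v')$ and note that $1-|v'|^2=v_d^2$ divides $a$. Hence $w|_{\pl(SM)}$ has degree $m-1$.

Extend $w|_{\pl(SM)}$ to a smooth $p_k$ of degree $m-1$. Then $u-\varrho^kp_k$ is divisible by $\varrho^{k+1}$ and solves an equation of the same form. Starting from $k=1$, induction and Borel's lemma give $p\sim\sum_{k\geq1}\varrho^kp_k$.
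\end{proof}

\begin{Lemma}\label{lem:ucp}
Suppose that $\pl M\neq\emptyset$. If $u\in\Omega_\ell$ is flat and $(X_++A_+)u=0$, then $u=0$.
\end{Lemma}

\begin{proof}
Extend $u$ by zero to a slightly larger connected manifold. It suffices to prove unique continuation from open sets. If $\ell=0$, then $u$ is parallel and this is clear.

Let $d=2$ and $\ell\geq1$. In isothermal coordinates, the coefficients of the two components of $u$ in $\mc H_{\pm\ell}$ satisfy, after conjugating one of them, systems $\pl_{\bar z}h+ah=0$ with $a$ smooth. Such a system has local invertible matrix solutions \cite{KM}. So locally $h$ is an invertible matrix times a holomorphic vector, and unique continuation follows.

Let $d\geq3$. Identify spherical harmonics of degree $\ell$ with homogeneous polynomials of that degree modulo $v\cdot v$. In an orthonormal frame, the symbol $\sigma(\zeta)$ of $X_+$ is multiplication by $\zeta\cdot v$. It is injective for every $\zeta\in\C^d\setminus\{0\}$, because $\C[v]/(v\cdot v)$ is a domain. By the Nullstellensatz, the maximal minors of $\sigma$ generate an ideal containing all monomials of some degree $N$. By Cramer's rule, for $|\alpha|=N$ we have $\zeta^\alpha\id=q_\alpha(\zeta)\sigma(\zeta)$, with $q_\alpha$ a matrix of homogeneous polynomials of degree $N-1$. Apply the corresponding differential operators to the equation. This expresses every derivative of $u$ of order $N$ linearly in terms of lower order derivatives. The $(N-1)$-jet of $u$ therefore satisfies a linear ODE along any curve, and so it vanishes.
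\end{proof}

For surfaces with boundary we use the two-dimensional case of a theorem of Chen, Erchenko and Gogolev.

\begin{Theorem}[{\cite[Theorem A]{CEG}}]\label{thm:CEG}
A compact surface with strictly convex boundary, no conjugate points and hyperbolic trapped set embeds isometrically in a closed Anosov surface.
\end{Theorem}

\begin{Theorem}\label{thm:degree}
Let $(M,g)$ be admissible with nonempty boundary. If $u$ solves \eqref{eq:transport}, $u|_{\pl(SM)}=0$ and $f$ has degree $m$, then $u$ has degree $m-1$.
\end{Theorem}

\begin{proof}
By Lemma \ref{lem:jets} we may assume that $u$, and hence $f$, is flat. In case (a), $u$ has finite degree by Theorem \ref{thm:npc}. In case (b), embed $M$ in a closed Anosov surface. Extend $u$ and $f$ by zero, and extend $A$ and $\Phi$ smoothly. Then Theorem \ref{thm:surf} shows that $u$ has finite degree.

If the top nonzero mode were $u_\ell$ with $\ell\geq m$, it would be flat and satisfy $(X_++A_+)u_\ell=0$. This contradicts Lemma \ref{lem:ucp}.
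\end{proof}

\section{Regularity for solutions of the transport equation}\label{sec:reg}

In this section $\pl M$ is nonempty and strictly convex, and $K$ is hyperbolic. The set $K$ is compact and lies in the interior of $SM$. The sets $\Gamma_\pm$ are closed and have measure zero \cite[Section 2.4]{G1}, so the complement of their union is dense. Both $E_s$ and $E_u$ have rank $d-1$. Theorem \ref{thm:removable} is trivial if $K$ is empty, so in proving it we assume $K\neq\emptyset$.

\subsection{Discs avoiding the trapped set}
We use the Hadamard--Perron graph transform (see \cite[Section 6.2]{KH}), starting from discs that miss $K$. Fix $T\geq1$ such that $D\varphi_T|_{E_s}$ and $D\varphi_{-T}|_{E_u}$ have norm at most $1/8$. Put $F=\varphi_T$ and $U_\delta=\{y\,;\,\dist(y,K)<\delta\}$. We take $\delta$ so small that $\varphi_t(\overline U_{2\delta})$ lies in the interior of $SM$ for $|t|\leq T$.

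For $y\in U_\delta$ choose a nearest point $p\in K$. Identify $\R^{d-1}\times\R^d$ with $E_u(p)\times(E_s(p)\oplus\R X)$, isometrically on each of the three summands. Parallel transport to $y$, followed by the exponential map of the Sasaki metric, gives a chart $\Theta_y$ centred at $y$. These charts and their inverses have uniformly bounded derivatives of each order.

Fix a small $\eps\leq1/10$. The splitting is uniformly continuous on $K$, so the following holds when $\delta$ and $r$ are small. If $y,F(y)\in U_\delta$, then the map
\[
(F^1,F^2)=\Theta_{F(y)}^{-1}\circ F\circ\Theta_y
\]
fixes $0$. On the ball of radius $2r$ its differential is within $\eps$ of a constant matrix $\mathrm{diag}(A_1,A_2)$ with $\norm{A_1^{-1}}\leq1/8$ and $\norm{A_2}\leq1$.

Let $L\geq1$ be a Lipschitz constant for $F^{\pm1}$ near $K$. Shrink $r<1$ so that the images under the charts of the ball of radius $2r$ have diameter less than $\delta/(2L)$. Let $B_r\subset\R^{d-1}$ be the closed ball of radius $r$.

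For $y\in U_\delta\setminus\Gamma_+$, let $N\geq0$ be maximal with $y,F^{-1}y,\dots,F^{-N}y\in U_\delta$. It is finite, because the backward orbit of $y$ leaves $SM$. Put $y_j=F^{j-N}y$. Maximality gives $\dist(y_0,K)\geq\delta/L$.

\begin{Lemma}\label{lem:discs}
There are smooth maps $\gamma_j:B_r\to\R^d$ and $h_j:B_r\to B_r$, with $\gamma_0=0$ and $\gamma_j(0)=0$, such that the discs $\iota_j(s)=\Theta_{y_j}(s,\gamma_j(s))$, $0\leq j\leq N$, satisfy
\[
\iota_{j+1}=F\circ\iota_j\circ h_j,\qquad\norm{D\gamma_j}\leq\eps,\qquad\norm{Dh_j}\leq1/7.
\]
For each $k$, the $C^k$ norms of $\gamma_j$ and $h_j$ are bounded independently of $y$ and $j$. All the discs avoid $K$, and $\iota_0(B_r)$ has distance at least $\delta/(2L)$ from $K$.
\end{Lemma}

\begin{proof}
Given $\gamma_j$, put $G(s)=F^1(s,\gamma_j(s))$, so that $\norm{DG-A_1}\leq2\eps$. By the contraction principle, $G$ has a smooth right inverse $h_j:B_r\to B_r$ with $h_j(0)=0$ and $\norm{Dh_j}\leq1/7$. Set $\gamma_{j+1}=F^2(h_j,\gamma_j\circ h_j)$. Then $\norm{D\gamma_{j+1}}\leq3\eps/7$.

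For $k\geq2$, differentiate the identity $\gamma_{j+1}\circ G=F^2(\,\cdot\,,\gamma_j)$ $k$ times on $h_j(B_r)$. With $w$ denoting the variable in $\R^d$, the coefficient of $D^k\gamma_j$ is $\pl_wF^2-D\gamma_{j+1}\,\pl_wF^1$, which has norm at most $2$. Once the derivatives of order less than $k$ are known to be uniformly bounded, we get
\[
\norm{D^k\gamma_{j+1}}_\infty\leq2\cdot7^{-k}\norm{D^k\gamma_j}_\infty+C_k.
\]
Induction on $k$ gives the uniform bounds for $\gamma_j$, and hence for $h_j$. The distance bound for $\iota_0$ follows from the choice of $r$. The other discs avoid $K$ because $K$ is invariant.
\end{proof}

Write $\iota^u_y=\iota_N$. Note that $\iota_j=\iota^u_{y_j}$. Reversing time gives discs $\iota^s_{y'}$ for $y'\in U_\delta\setminus\Gamma_-$, which also avoid $K$.

If $\eps,\delta,r$ are small, the tangent spaces of these discs are close to $E_u$ and $E_s$ at nearby points of $K$. At nearby points, the two tangent spaces and $X$ thus form a uniformly transverse direct sum. Since the discs are uniformly bounded in $C^2$, the inverse function theorem gives a constant $C_1$ with the following property. If $D=\dist(\iota^u_y(s),y')$ satisfies $C_1D\leq r-|s|$, then there are $s_1,s_2,t$ with
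\begin{equation}\label{eq:meet}
\iota^u_y(s_1)=\varphi_t(\iota^s_{y'}(s_2)),\qquad|s_1-s|+|s_2|+|t|\leq C_1D.
\end{equation}

\begin{Lemma}\label{lem:holes}
For each $\rho\in(0,r)$ there is $c(\rho)>0$ with the following property. For all $y\in U_\delta\setminus\Gamma_+$ and $s\in B_r$, some $s_1\in B_r$ satisfies $|s_1-s|\leq2\rho$ and $\dist(\iota^u_y(s_1),K)\geq c(\rho)$.
\end{Lemma}

\begin{proof}
Choose a finite subset of $U_\delta\setminus\Gamma_-$ that is $(\rho/C_1)$-dense in $U_\delta$. For $y'$ in this subset, the compact sets $\{\varphi_t(\iota^s_{y'}(s_2))\,;\,|t|,|s_2|\leq r\}$ avoid $K$. Their union has distance at least some $c(\rho)\in(0,\delta)$ from $K$.

After moving $s$ by at most $\rho$, we may assume that $|s|\leq r-\rho$. If $\iota^u_y(s)\notin U_\delta$, take $s_1=s$. Otherwise apply \eqref{eq:meet} with a nearest point $y'$ of the finite subset.
\end{proof}

\subsection{Removing the singularity}

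\begin{Lemma}\label{lem:bounded}
Under the hypotheses of Theorem \ref{thm:removable}, $u$ is bounded on $SM\setminus K$.
\end{Lemma}

\begin{proof}
Integrating the equation over time $T$ gives
\[
u(F(z))=S(z)u(z)+b(z),\qquad z\in U_{2\delta}\setminus K,
\]
where $S$ and $b$ are smooth on $\overline U_{2\delta}$. Fix $k\geq1$ with $7^{-k}\sup\norm S\leq1/4$.

Take $y\in U_\delta\setminus\Gamma_+$ and put $w_j=u\circ\iota_j$. These functions are smooth on $B_r$, since the discs avoid $K$. They satisfy
\[
w_{j+1}=\big((S\circ\iota_j)w_j+b\circ\iota_j\big)\circ h_j.
\]
By Lemma \ref{lem:discs} and the chain rule,
\begin{equation}\label{eq:rec}
\norm{D^kw_{j+1}}_\infty\leq\tfrac14\norm{D^kw_j}_\infty+C_2\big(1+\norm{w_j}_{C^{k-1}}\big).
\end{equation}
Here and below, the constants are independent of $y$ and $j$.

The function $u$ is bounded in $C^k$ on the set $\{\dist(\,\cdot\,,K)\geq c(\rho)\}$. Taylor's formula at the points $s_1$ of Lemma \ref{lem:holes} therefore gives
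\begin{equation}\label{eq:taylor}
\norm{w_j}_{C^{k-1}}\leq C_3\rho\norm{D^kw_j}_\infty+C(\rho),
\end{equation}
with $C_3$ independent of $\rho$. Choose $\rho$ so that $C_2C_3\rho\leq1/4$. Then \eqref{eq:rec} becomes
\[
\norm{D^kw_{j+1}}_\infty\leq\tfrac12\norm{D^kw_j}_\infty+C.
\]
The initial disc stays a fixed distance from $K$, so $\norm{D^kw_0}_\infty\leq C$. Hence $\norm{D^kw_N}_\infty$ is uniformly bounded. By \eqref{eq:taylor}, so is $|u(y)|=|w_N(0)|$. By density the bound holds on $U_\delta\setminus K$, and the complement of $U_\delta$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:removable}]
Let $Y_1,\dots,Y_q$ be smooth vector fields spanning $T(SM)$. Each $[X,Y_i]$ is a combination of the $Y_j$ with smooth coefficients. So $(u,Y_1u,\dots,Y_qu)$ solves a larger system of the same form, with coefficients smooth on $SM$. Iterating and applying Lemma \ref{lem:bounded}, we see that every derivative of $u$ is bounded on $SM\setminus K$.

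Let $y,y'\in U_\delta\setminus(\Gamma_+\cup\Gamma_-)$ be close. By \eqref{eq:meet} with $s=0$, they are joined by a path of length $O(\dist(y,y'))$ in $SM\setminus K$. This path runs along $\iota^u_y$, then along the flow, and then along $\iota^s_{y'}$. Hence each derivative of $u$ is locally Lipschitz on a dense subset of $U_\delta$, and it has a locally Lipschitz extension to $U_\delta$.

In a chart, integrating $du$ along the same path gives
\[
u(y')-u(y)=du(y)(y'-y)+O(|y'-y|^2).
\]
By density this holds for the extensions at all nearby points. Thus the extension of $u$ is $C^1$, and its differential is the extension of $du$. The same argument applies to every derivative of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
We work with \eqref{eq:transport} and put $\mc A=A+\Phi$. On $SM\setminus\Gamma_-$, let $u_+$ be the solution along orbits that vanishes at the exit point. On $SM\setminus\Gamma_+$, let $u_-$ be the solution that vanishes at the entry point. Since $I_{\nabla,\Phi}f=0$, these agree on their common domain. They define an $\mc E$-valued function $u$ on $SM\setminus K$ that vanishes on $\pl(SM)$. By strict convexity and the implicit function theorem, $u$ is smooth except possibly at vectors tangent to $\pl M$.

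Near such a vector we use the fold argument of \cite{PU,PSU12}. Extend $g,\mc A,f$ slightly beyond the boundary, and work in a flow box. At this vector, a boundary defining function satisfies $X\varrho=0$, $X^2\varrho<0$ and $d\varrho\neq0$. The Morse lemma with parameters gives coordinates $(t,z_1,z')$ in which the orbits are the lines $(z_1,z')=\mathrm{const}$ and $SM=\{t^2\leq z_1\}$.

In the box choose smooth solutions of $(X+\mc A)u'=-f$ and $(X+\mc A)S=0$, with $S$ an invertible matrix, and put $e=S^{-1}u'$. Since $u$ vanishes at both ends of each short orbit,
\[
u(t,z_1,z')=S(t,z_1,z')\big(e(t,z_1,z')-e(\pm\sqrt{z_1},z_1,z')\big)
\]
for both signs. So $e(t,t^2,z')$ is even in $t$. By Whitney's theorem \cite{Wh} it is a smooth function of $(t^2,z')$. Hence $u$ is smooth near the tangent vector as well.

Thus $u\in C^\infty(SM\setminus K)$. By Theorem \ref{thm:removable} it extends smoothly to $SM$. By continuity the extension is $\mc E$-valued and solves the equation. Theorem \ref{thm:degree} shows that it has degree $m-1$.
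\end{proof}

\section{Parallel transport and gauge equivalent connections}\label{sec:gauge}

We finish with the pseudolinearization argument of \cite{PSU12,GPSU}.

\begin{proof}[Proof of Theorem \ref{thm:nonlinear}]
Equip $\mathrm{End}(\mc E)$ with the connection and Higgs field
\[
\hat\nabla W=\nabla\circ W-W\circ\tilde\nabla,\qquad\hat\Phi W=\Phi W-W\tilde\Phi.
\]
The section
\[
f=(\hat\nabla_X+\hat\Phi)\id=(\nabla-\tilde\nabla)_v+\Phi-\tilde\Phi
\]
has degree one. Along a geodesic joining boundary points, let $U$ and $\tilde U$ be the parallel transports of the two pairs from the entry point. Then $(\hat\nabla_X+\hat\Phi)(U\tilde U^{-1})=0$. So $U\tilde U^{-1}-\id$ solves the transport equation with right-hand side $-f$. It vanishes at the entry point, and by hypothesis at the exit point. Therefore $I_{\hat\nabla,\hat\Phi}f=0$.

Theorem \ref{thm:linear} gives $W\in C^\infty(M;\mathrm{End}(\mc E))$ with $W|_{\pl M}=0$ and $(\hat\nabla_X+\hat\Phi)W=-f$. Put $Q=\id+W$. The parts of degree one and zero of the equation $(\hat\nabla_X+\hat\Phi)Q=0$ are
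\[
\nabla\circ Q=Q\circ\tilde\nabla,\qquad\Phi Q=Q\tilde\Phi.
\]
The first identity says that $Q$ intertwines the parallel transports of $\tilde\nabla$ and $\nabla$ along all curves. Since $M$ is connected and $Q|_{\pl M}=\id$, it follows that $Q$ is invertible everywhere, and unitary if both connections are.
\end{proof}

\end{document}
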